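\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}_c^\infty}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}

\title{\textbf{Distinction of the Steinberg representation for symmetric and spherical pairs}}
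\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non archimedean local field, and $H$ a reductive subgroup. We prove that the Steinberg representation $\St$ of $G$ is projective as a representation of $H$, unless $H$ contains an isotropic normal subgroup of $G$. We deduce an exact formula for the dimension of $\Hom_H(\St,\chi)$, for every symmetric subgroup $H$ and every character $\chi$, with no condition on the residual characteristic. In characteristic zero we treat all spherical subgroups. As applications, we prove Prasad's conjecture on the Steinberg representation for Galois pairs in every characteristic, and we compute the multiplicities for orthogonal subgroups of $GL(n)$, including over dyadic fields.
\end{abstract}

\section{Introduction}

Let $F$ be a non archimedean local field, $\bb G$ a connected reductive $F$-group, and $\St$ the Steinberg representation of $G=\bb G(F)$. Given a subgroup $\bb H$ of $\bb G$ and a character $\chi$ of $H=\bb H(F)$, we want to compute
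$$m(H,\chi)=\dim \Hom_H(\St,\chi).$$
We call $(\bb G,\bb H)$ a \emph{symmetric pair} in two situations. In the first, $F$ has characteristic different from $2$, and $\bb H$ is open in the group of fixed points of an $F$-involution $\theta$ of $\bb G$. In the second, that of \emph{Galois pairs}, $F$ is arbitrary, $\bb H$ is connected reductive, $\bb G=\Res_{E/F}\bb H_E$ for a separable quadratic extension $E/F$, and $\theta$ is the Galois involution. A parabolic subgroup $P$ is $\theta$-split if it is opposite to $\theta(P)$; in particular $G$ is $\theta$-split. We write $r(P)$ for the semisimple $F$-rank of a Levi factor of $P$.

The answer involves the following integers. Let $\bb J$ be a smooth affine $F$-group, $J^0$ the group of $F$-points of its identity component $\bb J^0$, and $X_J$ the lattice of $F$-rational characters of $\bb J^0$. For a character $\mu$ of $J=\bb J(F)$, we set
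$$e(J,\mu)=\frac{1}{|J/J^0|}\sum_{j\in J/J^0}\mu(j)\det(1-j\,|\,X_J)$$
if $\mu$ is trivial on $J^0$, and $e(J,\mu)=0$ otherwise. When $\bb J$ is connected, $e(J,\mu)$ is $1$ if $X_J=0$ and $\mu=\1$, and is $0$ in all other cases.

\begin{thmA}
Let $(\bb G,\bb H)$ be a symmetric pair, $\bb A$ the largest central split torus of $\bb G$ contained in $\bb H$, and $\chi$ a character of $H$. If $\bb H$ contains an isotropic simple factor of $\bb G$, or if $\chi$ is non trivial on $A$, then $m(H,\chi)=0$. Otherwise
$$m(H,\chi)=\sum_{P}(-1)^{r(P)}\,e\big((P\cap H)/A,\chi\big),$$
where $P$ runs over the finitely many $H$-conjugacy classes of $\theta$-split parabolic subgroups of $G$.
\end{thmA}

In characteristic zero, Theorem \ref{spherical} and Proposition \ref{reduction} compute $m(H,\chi)$ in the same way for every subgroup, reductive or not, which has finitely many orbits on the flag variety. The main step towards these formulas is the following result, which needs no finiteness assumption.

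\begin{thmB}
Let $\bb H$ be a reductive subgroup of $\bb G$. Then $\St$ is projective in the category of smooth representations of $H$ if and only if $\bb H$ contains neither a non trivial central split torus nor an isotropic simple factor of $\bb G$.
\end{thmB}

For Galois pairs the sum in Theorem A can be evaluated. Let $\omega_{H,E}$ be Prasad's quadratic character of $H$ (see Section \ref{character}), and $\tilde{\bb H}$ the simply connected cover of the derived group of $\bb H$.

\begin{thmC}
Let $(\bb G,\bb H)$ be a Galois pair, in any characteristic, and $\chi$ a character of $H$ trivial on the image of $\tilde{\bb H}(F)$. Then $m(H,\chi)=1$ if $\chi=\omega_{H,E}$, and $m(H,\chi)=0$ otherwise.
\end{thmC}

The condition on $\chi$ is automatic when $\bb H$ has no anisotropic simple factor, for instance when $\bb H$ is quasi-split. It cannot be removed in general (Remark \ref{two}).\\

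Theorem C was conjectured by Prasad (\cite{P01}, \cite{P15}). For $GL(n)$ it goes back to \cite{AR}. Broussous and Court\`es proved it for split groups in odd residual characteristic (\cite{B}, \cite{C15}, \cite{C17}), and Matringe for inner forms of $GL(n)$ in characteristic different from $2$ (\cite{M}). Beuzart-Plessis then settled the case of characteristic zero by means of a local trace formula (\cite{BP}). Theorem C is thus new only in positive characteristic. The proof in \cite{BP} also passes through the sum of Theorem A, which is obtained there for Galois pairs from the Harish-Chandra character of $\St$, and Section \ref{galois} reproves in all characteristics the identity by which it is evaluated there.

Less was known for other symmetric pairs. Chommaux treated the pairs of Prasad and Takloo-Bighash (\cite{Ch}). In odd residual characteristic, Wang and Zou gave a general upper bound for $m(H,\chi)$, proved it sharp under several further assumptions, and computed the multiplicity for orthogonal subgroups of $GL(n)$ (\cite{WZ}). Shtotland gave a criterion of distinction when $\bb G$ and $\bb H$ are split, again in odd residual characteristic (\cite{Sh}). Theorem A has none of these restrictions. In Section \ref{orth} we use it to recover the orthogonal multiplicities of \cite{WZ} and to find them over dyadic fields, where they grow exponentially with $n$ instead of quadratically.

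The idea of computing a multiplicity as an Euler--Poincar\'e characteristic is due to Prasad (\cite{P18}); see also the conjectural formulas of Wan for spherical varieties (\cite{W}). Prasad predicted that the Steinberg representation of $GL(n+1)$ is projective over $GL(n)$. This case of Theorem B was proved by Chan and Savin with Hecke algebras (\cite{CS19}, \cite{CS21}).\\

Let us describe the proof. As in \cite{M}, we start from the definition of $\St$ by functions on flag varieties and apply Mackey theory. The delicate point in that approach is to decide which linear forms extend from an orbit to the whole flag variety, and which ones descend to $\St$. Theorem B removes it: the multiplicity becomes an Euler characteristic, hence a sum over the orbits. For a symmetric pair, the orbits which are not $\theta$-split contribute zero (Lemma \ref{stab}). This is close to an observation of Prasad reported in \cite{M}.

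To prove Theorem B, we show that projectivity can be tested on a cocompact subgroup of $H$ (Lemma \ref{cocompact}). We choose a solvable one, of the form $\Lambda\ltimes U$ with $\Lambda$ a lattice in a split torus and $U$ unipotent. It lies in a minimal parabolic subgroup of $G$, on which $\St$ is the space of test functions on the big cell by a theorem of Borel and Serre. This model was recently used by Liu and Prasad to restrict $\St$ to unipotent subgroups (\cite{LP}). We find that $\St$ is a multiple of the regular representation of $\Lambda\ltimes U$ (Proposition \ref{solvable}).

\section{Notations and general facts}

Algebraic groups and their subgroups are smooth, affine and defined over $F$, unless otherwise stated. They are written in boldface, their groups of $F$-points in italics, and their Lie algebras in gothic letters. Reductive groups other than $\bb G$ may be disconnected. A simple factor of $\bb G$ is an almost $F$-simple factor of its derived group. For a cocharacter $\lambda$ of $\bb J$, we use the subgroups $P_{\bb J}(\lambda)=Z_{\bb J}(\lambda)\ltimes U_{\bb J}(\lambda)$ of Section 2.1 of \cite{CGP}. They are smooth, and $U_{\bb J}(\lambda)$ is split unipotent. We fix a uniformiser $\varpi$ of the ring of integers $O$ of $F$.

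Representations and characters are smooth and complex, and $\ind$ is un-normalised compact induction. The modulus character $\delta_J$ is normalised so that it equals $|\det \mathrm{Ad}|$ for an algebraic group. We write $\rH_i(J,\cdot)$ for the derived functors of the coinvariants $V\mapsto V_J$. The following facts are standard.

\begin{prop}\label{hom}
Let $H$ be a second countable, locally compact, totally disconnected group, and $J$ a closed subgroup.
\begin{enumerate}
\item The regular representation $\Cc(H)$ is projective. Restriction to $J$ preserves projectivity. If $J$ is normal, so does the functor $V\mapsto V_J$, with values in representations of $H/J$.
\item If $J$ is normal and $\rH_i(J,V)=0$ for $i>0$, then $\rH_i(H,V)\simeq \rH_i(H/J,V_J)$ for all $i$.
\item $\rH_i(H,\ind_J^H W)\simeq \rH_i(J,W\otimes\delta_H\delta_J^{-1})$.
\item If $J\backslash H$ is compact, then $\Ext^i_H(V,\ind_J^H W)\simeq\Ext^i_J(V,W)$.
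\end{enumerate}
\end{prop}
\begin{proof}
The representations $\ind_K^H\1$, for $K$ compact open, are projective generators, and their restrictions to $J$ are sums of representations of the same kind. The space $\Cc(H)$ is the union of an increasing sequence of them, each a direct summand of the next. The functor $V\mapsto V_J$ has an exact right adjoint. This gives 1, and 2 follows by taking $J$-coinvariants in a projective resolution. In degree zero, 3 and 4 are the two forms of Frobenius reciprocity (2.28 and 2.29 of \cite{BZ}). They extend to all degrees because restriction and induction are exact and preserve projectivity; for induction, use $\ind_J^H\Cc(J)\simeq\Cc(H)$.
\end{proof}

Let $\cP$ be the set of parabolic $F$-subgroups of $\bb G$, and $\cP_k$ the subset where $r(P)=k$. Each $\cP_k$ is a finite union of flag varieties $G/P$. We put $r=r(G)$. The letter $\bb P_0$ will denote a minimal parabolic subgroup, $\bb N_0$ its unipotent radical, and $\bb A_0$ a maximal split torus of $\bb P_0$. The next result is due to Borel and Serre (Section 3 of \cite{BS}, see also \cite{LP}).

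\begin{prop}\label{BS}
There is an exact sequence of representations of $G$
$$0\to\mathcal C^\infty(\cP_r)\to\dots\to\mathcal C^\infty(\cP_1)\to\mathcal C^\infty(\cP_0)\to\St\to0.$$
The functions supported in the big cell of $\cP_0$ map isomorphically onto $\St$. Hence $\St\simeq\Cc(N_0)$, with $N_0$ acting by left translations and $A_0$ by conjugation.
\end{prop}

We also need some structure theory, valid in all characteristics. If $\bb L$ is semisimple and simply connected, then $\rH^1(F,\bb L)=1$. An anisotropic absolutely simple adjoint group is of the form $PGL(1,D)$, with $D$ a central division algebra. These two results are due to Kneser and to Bruhat and Tits (\cite{BrT}). The set $\rH^1(F,\bb L)$ is finite for $\bb L$ connected reductive (III.4.3 of \cite{Se}). Every semisimple group has an anisotropic maximal torus (Section 2.4 of \cite{DB}). Finally, by I.2.3 of \cite{Mar}, the group of points of a simply connected group without anisotropic factors is perfect, and a central isogeny of semisimple groups has closed, normal and cocompact image on points.

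\section{Restriction of the Steinberg representation}

We say that a subgroup $\bb H$ of $\bb G$ is \emph{degenerate} if it satisfies one of the following conditions.
\begin{itemize}
\item[(D1)] $\bb H$ contains a non trivial central split torus of $\bb G$.
\item[(D2)] $\bb H$ contains an isotropic simple factor of $\bb G$.
\item[(D3)] $\bb H$ lies in a proper parabolic subgroup $\bb Q$, whose unipotent radical $\bb N_Q$ is contained in the derived group of $\bb H^0$.
\end{itemize}
A reductive subgroup never satisfies (D3).

\subsection{Split solvable subgroups}

\begin{LM}\label{cocompact}
Let $R\subset H$ be closed subgroups of $G$ with $R\backslash H$ compact. A representation $V$ of $H$ which is projective over $R$ is projective over $H$.
\end{LM}
\begin{proof}
The group $H$ acts on the extended building of $G$, a contractible cell complex of finite dimension $d$, and the stabilisers of cells are compact and open. Tensoring the chain complex with $V$, we get a resolution of $V$ by sums of representations induced from compact open subgroups, which are projective. Hence $\Ext^i_H(V,\cdot)=0$ for $i>d$.

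By Proposition \ref{hom}, the representation $I=\ind_R^H(\delta_R\delta_H^{-1})$ has a nonzero invariant linear form. For every representation $W$ of $H$ we thus have an exact sequence
$$0\to W'\to W\otimes I\to W\to 0.$$
As $W\otimes I$ is induced from $R$, the same proposition gives $\Ext^i_H(V,W\otimes I)=0$ for $i\geq1$. So $\Ext^i_H(V,W)\simeq\Ext^{i+1}_H(V,W')$ for $i\geq 1$. Repeating this $d$ times, we obtain $\Ext^1_H(V,W)=0$.
\end{proof}

\begin{LM}\label{free}
Let $\bb S$ be a split torus acting linearly, with finite kernel, on a finite dimensional $F$-vector space $Y$. Put $\Lambda=\{\nu(\varpi),\ \nu\in X_*(\bb S)\}$. Then $\Cc(Y)$ is a free $\C[\Lambda]$-module.
\end{LM}
\begin{proof}
Let $W\subset\Cc(F)$ be spanned by the characteristic function of $O$ and by the functions supported in $O^*$ with integral zero. Averaging a function over the shells $\varpi^kO^*$, one sees that $\Cc(F)$ is the direct sum of the dilates of $W$ by the $\varpi^k$, $k\in\Z$. So $\Cc(F)$ is free over $\C[\Z]$, and $\Cc(F^n)$ is free over $\C[\Z^n]$. In a basis of weight vectors of $Y$, the group $\Lambda$ acts through a homomorphism $\Lambda\to\Z^n$. It is injective by assumption, so $\C[\Z^n]$ is free over $\C[\Lambda]$.
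\end{proof}

\begin{prop}\label{solvable}
Let $\bb S\subset\bb A_0$ be a torus, and $\bb U\subset\bb N_0$ a subgroup normalised by $\bb S$. Put $Y=\f n_0/\f u$, and suppose that:
\begin{itemize}
\item[(a)] there is an $S$-equivariant map $\sigma:Y\to N_0$ such that $(u,y)\mapsto u\sigma(y)$ is a homeomorphism from $U\times Y$ onto $N_0$;
\item[(b)] no non trivial subtorus of $\bb S$ acts trivially on $Y$.
\end{itemize}
Then $\St$ is projective over every closed subgroup of $G$ which contains $SU$ as a cocompact subgroup.
\end{prop}
\begin{proof}
The group $R=\Lambda\ltimes U$ is closed and cocompact in $SU$. By Proposition \ref{BS} and (a), we have $\St\simeq\Cc(U)\otimes\Cc(Y)$. Here $U$ acts by left translations on the first factor, and $\Lambda$ acts diagonally. By (b) and Lemma \ref{free}, this is a direct sum of copies of $\Cc(U)\otimes\C[\Lambda]$, which is the regular representation $\Cc(R)$. Hence $\St$ is projective over $R$, and Lemma \ref{cocompact} applies.
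\end{proof}

\subsection{Reductive subgroups}

The following statement is Theorem B.

\begin{thm}\label{proj}
Let $\bb H$ be a reductive subgroup of $\bb G$. Then $\St$ is projective over $H$ if and only if $\bb H$ is not degenerate.
\end{thm}
\begin{proof}
Suppose that $\bb H$ is not degenerate. Let $\bb S$ be a maximal split torus of $\bb H$, and $\lambda\in X_*(\bb S)$ a cocharacter orthogonal to no nonzero weight of $\bb S$ in $\f g$. Put $\bb M=Z_{\bb G}(\lambda)=Z_{\bb G}(\bb S)$, $\bb N=U_{\bb G}(\lambda)$ and $\bb U=U_{\bb H}(\lambda)$. Then $\bb U$ is the unipotent radical of a minimal parabolic subgroup of $\bb H^0$, so $SU$ is cocompact in $H$. Choose $\bb A_0$ and $\bb P_0$ with $\bb S\subset\bb A_0\subset\bb P_0\subset\bb{MN}$. We check the two conditions of Proposition \ref{solvable}.

For (a), note that $\lambda$ contracts $\bb N$ to the identity. It thus defines a grading of $F[\bb N]$ by non negative integers, with $F$ in degree zero. Let $x_1,\dots,x_n\in F[\bb N]$ be weight vectors for $\bb S$ vanishing at $1$, whose differentials form a basis of $\f n^*$. They generate $F[\bb N]$ by the graded Nakayama lemma. As $\dim\bb N=n$, they identify $\bb N$ with a vector space on which $\bb S$ acts linearly. Order them so that $dx_1,\dots,dx_k$ restrict to a basis of $\f u^*$, and let $\bb Y'$ be the subspace $x_1=\dots=x_k=0$. The product map $\bb U\times\bb Y'\to\bb N$ is $\bb S$-equivariant, and its differential at the origin is bijective. By the graded Nakayama lemma again it is a closed immersion, hence an isomorphism for reasons of dimension. Moreover $\bb Y'\simeq\f n/\f u$ as a representation of $\bb S$. Finally $\bb N_0=\bb N\rtimes(\bb N_0\cap\bb M)$, and $\bb N_0\cap\bb M$ is an affine space on which $\bb S$ acts trivially. This proves (a).

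For (b), suppose that a non trivial cocharacter $\nu$ of $\bb S$ acts trivially on $\f n_0/\f u$, hence on $\f n/\f u$. As $\bb G$ and $\bb H$ are reductive, the multiplicities of the weights of $\bb S$ in $\f g$ and in $\f h$ are invariant under $a\mapsto-a$. The same is then true for $\f g/\f h$, and so $\nu$ acts trivially on $\f g/\f h$. Comparing Lie algebras, we get $U_{\bb H}(\pm\nu)=U_{\bb G}(\pm\nu)$. These two groups are non trivial, since $\nu$ is not central in $\bb G$ by the failure of (D1). The subgroup of $\bb H$ that they generate is normalised by $Z_{\bb G}(\nu)$, hence by $\bb G$. It therefore contains an isotropic simple factor of $\bb G$, which is excluded. This proves (b), and $\St$ is projective over $H$.

Conversely, suppose that $\bb H$ contains a group $\bb K$ which is a non trivial central split torus or an isotropic simple factor of $\bb G$. Let $\bb A_1\neq1$ be the maximal torus of $\bb A_0\cap\bb K$, and put $N_1=N_0\cap K$. Since $A_1$ acts trivially on $N_1\backslash N_0$, Proposition \ref{BS} shows that $\St_{N_1}$ is nonzero and that $A_1$ acts on it by a character. It is thus not projective over $A_1$. By Proposition \ref{hom}, $\St$ is projective neither over $A_1N_1$ nor over $H$.
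\end{proof}

\subsection{Arbitrary subgroups in characteristic zero}

\begin{thm}\label{proj0}
If $F$ has characteristic zero and $\bb H$ is any non degenerate subgroup of $\bb G$, then $\St$ is projective over $H$.
\end{thm}
\begin{proof}
Let $\bb S\ltimes\bb U$ be a maximal connected split solvable subgroup of $\bb H$. By Sections 8 and 9 of \cite{BT65}, $SU$ is cocompact in $H$, and we may choose $\bb P_0$ and $\bb A_0$ with $\bb S\subset\bb A_0$ and $\bb U\subset\bb N_0$.

Let $\bb N_0=\bb N^1\supset\dots\supset\bb N^{c+1}=1$ be the lower central series, and $Y_k$ an $\bb S$-stable complement of $(\f u\cap\f n^k)+\f n^{k+1}$ in $\f n^k$. The group $\bb U\bb N^{k+1}$ is normal in $\bb U\bb N^k$, and $\exp$ identifies $Y_k$ with the quotient. So condition (a) of Proposition \ref{solvable} holds with $\sigma(y_1,\dots,y_c)=\exp(y_c)\cdots\exp(y_1)$.

Suppose that (b) fails, and let $\bb S'\neq1$ be a subtorus of $\bb S$ acting trivially on $\f n_0/\f u$. Let $\bb P\supset\bb P_0$ be the parabolic subgroup attached to the set $I$ of simple roots trivial on $\bb S'$. It is proper, as $\bb S'$ is not central. If a positive root $\beta$ is non trivial on $\bb S'$, its root space lies in $\f u$, and therefore in $[\f s',\f u]\subset[\f h,\f h]$. This applies to the roots which are the sum of one simple root outside $I$ and of elements of $I$. Their root spaces generate $\f n_P$, so $\f n_P\subset[\f h,\f h]$.

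Let $\bb C$ be the intersection of the conjugates of $\bb P$ under $\bb H(\overline F)$, and $\f k$ the sum of the corresponding conjugates of $\f n_P$. Both are defined over $F$ and normalised by $\bb H$, and $\f k$ is an ideal of $\f h$ contained in $[\f h,\f h]$. For the trace form of a faithful representation of $\bb G$ we have $\f k=\f c^\perp$, whence $[\f c,\f k]\subset\f k$. If $\bb C$ is reductive, the form is non degenerate on $\f c$. Then $\f g=\f c\oplus\f k$, so $\f k$ is an ideal of $\f g$ containing $\f n_P$, and (D2) holds. If $\bb C$ is not reductive, the normaliser of its unipotent radical lies in a proper parabolic $F$-subgroup $\bb Q$, by the theorem of Borel and Tits (\cite{BT71}). Then $\bb Q$ contains $\bb H$ and $\bb C$, and
$$\f n_Q=\f q^\perp\subset\f c^\perp\subset[\f h,\f h],$$
so (D3) holds. Both cases are excluded, and Proposition \ref{solvable} applies.
\end{proof}

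For a degenerate subgroup, the multiplicity either vanishes or can be computed in a group of smaller dimension.

\begin{prop}\label{reduction}
Let $\chi$ be a character of $H$. In 1 and 2 the field $F$ is arbitrary, and in 3 it has characteristic zero.
\begin{enumerate}
\item Suppose that $\bb H$ contains a central split torus $\bb A$ of $\bb G$. If $\chi$ is trivial on $A$, then $m(H,\chi)$ is the multiplicity $m(H/A,\chi)$ for the pair $(\bb G/\bb A,\bb H/\bb A)$. Otherwise it is zero.
\item In case {\rm(D2)}, $m(H,\chi)=0$.
\item In case {\rm(D3)}, $\chi$ is trivial on $N_Q$, and $m(H,\chi)$ is the multiplicity $m(H/N_Q,\chi\delta_Q^{-1})$ for the pair $(\bb Q/\bb N_Q,\bb H/\bb N_Q)$.
\end{enumerate}
\end{prop}
\begin{proof}
The first point follows from Hilbert's Theorem 90, since $\St$ is inflated from $G/A$. For the second, the restriction of $\St$ to an isotropic simple factor is a multiple of the Steinberg representation of that factor, which is irreducible and infinite dimensional.

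For the third, let $\f r\supset\f n_Q$ be the Lie algebra of the unipotent radical of $\bb H$, and $\psi$ a non trivial character of $F$. On $\f r$ we have $\chi\circ\exp=\psi\circ\ell$ for a unique linear form $\ell$. This form is $H$-invariant, so it vanishes on $[\f h,\f r]$. A Levi decomposition of $\f h$ shows that $[\f h,\f r]=\f r\cap[\f h,\f h]$, which contains $\f n_Q$. So $\chi$ is trivial on $N_Q$. It remains to recall that $\St_{N_Q}$ is the twist by $\delta_Q$ of the Steinberg representation of $Q/N_Q$.
\end{proof}

\section{The case of spherical and symmetric pairs}

\subsection{Contribution of an orbit}

We say that $\bb J$ has a \emph{Levi decomposition} if $\bb J=\bb L\ltimes\bb V$, with $\bb L$ reductive and $\bb V$ split unipotent. This is always so in characteristic zero.

\begin{LM}\label{euler}
Suppose that $\bb J$ has a Levi decomposition, and let $\mu$ be a character of $J$. Then $\bigoplus_i\rH_i(J,\mu)$ has finite dimension, and
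$$\sum_i(-1)^i\dim\rH_i(J,\mu)=e(J,\mu)=e(J,\mu^{-1}).$$
This number is zero if $\bb J$ has an $F$-rational character which is non trivial on $\bb J^0$.
\end{LM}
\begin{proof}
Let $J^1=L^1\ltimes V$ be the common kernel in $J^0$ of the $|\xi|$, for $\xi\in X_J$. It is open and normal in $J$, and $J^0/J^1$ is a lattice of full rank in $\Hom(X_J,\Q)$. Call a group acyclic if its homology with coefficients in any character vanishes in positive degrees. Compact groups are acyclic, and so is $V$, which is an increasing union of compact groups. By Proposition \ref{hom}, acyclicity is preserved by extensions and by quotients by finite subgroups.

Let $\bb L'$ be the product of the isotropic factors of the simply connected cover of the derived group of $\bb L^0$. The group $L'$ has no non trivial character. The chain complex of its building is a projective resolution of $\1$, whose coinvariants form the chain complex of a closed chamber. So $L'$ is acyclic. The map $L'\to L^1$ has finite kernel and closed, normal, cocompact image. Hence $L^1$ and $J^1$ are acyclic.

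It follows that $\rH_i(J,\mu)=\rH_i(J/J^1,\mu_{J^1})$. A lattice has no homology with coefficients in a non trivial character, so these spaces vanish unless $\mu$ is trivial on $J^0$. In that case
\begin{equation}\label{wedge}
\rH_i(J,\mu)\simeq\Big(\mu\otimes\bigwedge\nolimits^i\Hom(X_J,\C)\Big)_{J/J^0}.
\end{equation}
Taking traces gives both equalities, because $j$ and $j^{-1}$ have the same characteristic polynomial on $X_J$. Finally, a character of $\bb J$ non trivial on $\bb J^0$ gives a nonzero vector of $X_J$ fixed by $J$, and then every determinant in the definition of $e(J,\mu)$ is zero.
\end{proof}

\begin{thm}\label{spherical}
Let $\bb H$ be a non degenerate subgroup of $\bb G$ such that $H$ has finitely many orbits on $\cP_0$. Suppose either that $F$ has characteristic zero, or that $\bb H$ is reductive and that all the groups $\bb P\cap\bb H$, for $P\in\cP$, are smooth and have a Levi decomposition. Then for every character $\chi$ of $H$,
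$$m(H,\chi)=\sum_{P\in H\backslash\cP}(-1)^{r(P)}\,e(P\cap H,\chi\,\delta_{P\cap H}\,\delta_H^{-1}).$$
\end{thm}
\begin{proof}
The group $H$ has finitely many orbits on each $\cP_k$. By Section 1 of \cite{BZ}, $\mathcal C^\infty(\cP_k)$ has a finite filtration with one sub-quotient $\ind_{P\cap H}^H\1$ for each orbit. By Proposition \ref{hom} and Lemma \ref{euler}, the homology of $H$ with coefficients in $\chi^{-1}\otimes\ind_{P\cap H}^H\1$ has finite total dimension, and its Euler characteristic is $e(P\cap H,\chi\delta_{P\cap H}\delta_H^{-1})$. The exact sequence of Proposition \ref{BS} now shows that the sum in the statement equals
$$\sum_i(-1)^i\dim\rH_i(H,\St\otimes\chi^{-1}).$$
By Theorem \ref{proj} or Theorem \ref{proj0}, $\St\otimes\chi^{-1}$ is projective over $H$. Only the term $i=0$ remains, and it is $m(H,\chi)$.
\end{proof}

The reductions of Proposition \ref{reduction} preserve the finiteness of the number of orbits. In characteristic zero, the multiplicity is therefore determined for all spherical subgroups, degenerate or not.

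\subsection{Symmetric pairs}

In this section $(\bb G,\bb H)$ is a symmetric pair.

\begin{LM}\label{stab}
For $P\in\cP$, the group $\bb J=\bb P\cap\bb H$ is smooth and has a Levi decomposition. If $P$ is not $\theta$-split, the character $\xi=\det(\mathrm{Ad}\,|\,\f n_P)$ of $\bb P$ is non trivial on $\bb J^0$. Moreover, $H$ has finitely many orbits on $\cP$.
\end{LM}
\begin{proof}
The group $\bb B=\bb P\cap\theta(\bb P)$ is smooth and connected, and contains a maximal torus of $\bb G$. The group $\bb J$ is open in $\bb B^\theta$, hence smooth. There is a $\theta$-stable maximal $F$-torus $\bb T$ in $\bb B$. In characteristic different from $2$ this is proved in Section 2 of \cite{HW}. For a Galois pair we have $\bb B=\Res_{E/F}\bb J_E$, and we take the torus coming from a maximal $F$-torus of $\bb J$.

Fix a scalar product on $X^*(\bb T)\otimes\Q$ invariant under the Weyl group, the Galois group and $\theta$. Let $\lambda$ be a cocharacter of $\bb T$ corresponding to a positive multiple of $\xi$. It is defined over $F$, and we have $\bb P=P_{\bb G}(\lambda)$ and $\theta(\bb P)=P_{\bb G}(\theta\lambda)$. Put $\nu=\lambda+\theta\lambda$, which is a cocharacter of $\bb J^0$. Both $\lambda$ and $\theta\lambda$ are non negative on the roots of $\bb B$. Hence $\bb B=P_{\bb B}(\nu)$, and $Z_{\bb B}(\nu)$ is the $\theta$-stable reductive group $\bb M=Z_{\bb G}(\lambda)\cap Z_{\bb G}(\theta\lambda)$. It follows that
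$$\bb J=P_{\bb J}(\nu)=(\bb M\cap\bb H)\ltimes U_{\bb J}(\nu),$$
and $\bb M\cap\bb H$ is reductive because it is open in $\bb M^\theta$. Next, $\langle\xi,\nu\rangle$ is a positive multiple of $(\lambda,\nu)=(\nu,\nu)/2$. So if $\xi$ is trivial on $\bb J^0$, then $\theta\lambda=-\lambda$, and $P$ is $\theta$-split.

In characteristic different from $2$, the last assertion is Corollary 6.16 of \cite{HW}. For a Galois pair, a flag variety of $\bb G$ becomes a product of two flag varieties of $\bb H$ over a separable closure $F^s$. It has finitely many $\bb H(F^s)$-orbits by the Bruhat decomposition. The $H$-orbits in the $\bb H(F^s)$-orbit of $P$ inject into $\rH^1(F,\bb J)$. This set injects into $\rH^1(F,\bb M\cap\bb H)$, since the Galois twists of a split unipotent group are split. It is finite because $\bb M\cap\bb H$ is connected reductive in this case.
\end{proof}

\begin{proof}[Proof of Theorem A]
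The cases of vanishing are given by Proposition \ref{reduction}. In the remaining case, the same proposition allows us to pass to the pair $(\bb G/\bb A,\bb H/\bb A)$, which is not degenerate. It has the same set $\cP$, with stabilisers $(\bb P\cap\bb H)/\bb A$. By Lemma \ref{stab}, Theorem \ref{spherical} applies to it. If $P$ is not $\theta$-split, the character $\xi$ is trivial on $\bb A$ but not on $(\bb P\cap\bb H)^0$, so the term of $P$ vanishes by Lemma \ref{euler}. If $P$ is $\theta$-split, then $\bb P\cap\bb H$ is reductive, as is $\bb H$, and the modulus characters are trivial.
\end{proof}

\section{The case of Galois pairs}\label{galois}

Here $\bb H$ is connected reductive and $G=\bb H(E)$, so that $\cP$ is the set of parabolic $E$-subgroups of $\bb H$. Let $\Gamma_E\subset\Gamma$ be the absolute Galois groups of $E$ and $F$. We write $\eta$ for the quadratic character attached to $E/F$, either of $\Gamma$ or of $F^*$. Let $\bb T_E$ be the norm one torus of $E/F$. We identify $\rH^1(F,\bb T_E)=F^*/N_{E/F}(E^*)$ with $\{\pm1\}$.

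\subsection{Preliminary remarks on Prasad's character}\label{character}

Let $\bb Z$ be the scheme theoretic centre of $\tilde{\bb H}$. It need not be smooth, and we use flat cohomology for it. The isogeny from $\tilde{\bb H}$ to the adjoint group gives a homomorphism
$$\partial:H\to\bb H_{ad}(F)\to\rH^1(F,\bb Z).$$
The half sum $\rho$ of the positive roots restricts to an $F$-homomorphism $\bb Z\to\mu_2$. Prasad's character (\cite{P01}, and Section 8 of \cite{P15}) is the composite
$$\omega_{H,E}:H\overset{\partial}{\longrightarrow}\rH^1(F,\bb Z)\overset{\rho}{\longrightarrow}\rH^1(F,\mu_2)=F^*/F^{*2}\overset{\eta}{\longrightarrow}\{\pm1\}.$$

Let $\Delta$ be the set of vertices of the absolute Dynkin diagram of $\bb H$, with its usual action $*$ of $\Gamma$ and its opposition involution $\iota$. We define the \emph{twisted action} by $\gamma\circ\alpha=\gamma*\alpha$ if $\gamma\in\Gamma_E$, and $\gamma\circ\alpha=\iota(\gamma*\alpha)$ otherwise. A twisted orbit consists of one or two $\Gamma_E$-orbits. We call it \emph{elliptic} in the first case, and we denote by $\Omega$ the set of elliptic orbits.

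Let $\lambda_\alpha$, for $\alpha\in\Delta$, be the fundamental weights. For a union $\Sigma$ of twisted orbits, let $\bb D_\Sigma$ be the torus with character group $\bigoplus_{\alpha\in\Sigma}\Z\lambda_\alpha$ and Galois action
\begin{equation}\label{action}
\gamma(\lambda_\alpha)=\eta(\gamma)\lambda_{\gamma\circ\alpha}.
\end{equation}
Since $\lambda_\alpha+\lambda_{\iota\alpha}$ is in the root lattice, restriction of weights defines an $F$-homomorphism $\bb Z\to\bb D_\Sigma$.

Let $o$ be a twisted orbit, and $F_o$ the fixed field of the stabiliser of one of its points. Then $\bb D_o=\Res_{F_o/F}(\bb T_E)_{F_o}$, and the character $\sum_{\alpha\in o}\lambda_\alpha$ defines the norm map $\bb D_o\to\bb T_E$. If $o$ is not elliptic, then $E\subset F_o$, so $\bb D_o$ is isotropic and $\rH^1(F,\bb D_o)=1$. If $o$ is elliptic, then $EF_o/F_o$ is quadratic and $\bb D_o$ is anisotropic. In this case the norm
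$$\rH^1(F,\bb D_o)=F_o^*/N_{EF_o/F_o}((EF_o)^*)\to\rH^1(F,\bb T_E)=\{\pm1\}$$
is bijective, by local class field theory. For $o\in\Omega$, we thus get a character
$$\epsilon_o:H\to\rH^1(F,\bb Z)\to\rH^1(F,\bb D_o)=\{\pm1\}.$$

\begin{LM}\label{product}
One has $\omega_{H,E}=\prod_{o\in\Omega}\epsilon_o$.
\end{LM}
\begin{proof}
We have $\rho=\sum_{\alpha\in\Delta}\lambda_\alpha$, so the composite $\bb Z\to\bb D_\Delta=\prod_o\bb D_o\to\bb T_E$ is $\rho:\bb Z\to\mu_2\subset\bb T_E$. The inclusion of $\mu_2$ induces on $\rH^1$ the projection $F^*/F^{*2}\to F^*/N_{E/F}(E^*)$. The lemma follows by applying $\rH^1$, since the non elliptic orbits do not contribute.
\end{proof}

\subsection{Orbits of $\theta$-split parabolic subgroups}

The \emph{cotype} of a parabolic subgroup is the complement in $\Delta$ of the diagram of its Levi factor. Let $\Delta_E$ be the cotype of the minimal parabolic $E$-subgroups. It is stable under $\iota$ and $\Gamma$. The cotypes of the elements of $\cP$ are the $\Gamma_E$-stable subsets $\Sigma$ of $\Delta_E$, and $r(P)$ is the number of $\Gamma_E$-orbits in $\Delta_E-\Sigma$.

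The cotype of a $\theta$-split parabolic subgroup is a union of twisted orbits. Conversely, let $\Sigma\subset\Delta_E$ be such a union. The $\theta$-split parabolic subgroups of cotype $\Sigma$ are the $F$-points $X_\Sigma$ of an open subvariety $\bb X_\Sigma$ of a flag variety of $\bb G$. Over $F^s$, it is the variety of pairs of opposite parabolic subgroups of $\bb H$ whose first member has cotype $\Sigma$. So it is non empty and homogeneous under $\tilde{\bb H}$. The set $X_\Sigma$ is non empty as well, because the $F$-points of the flag variety are Zariski dense.

For $P\in X_\Sigma$, let $\bb L_P$ and $\tilde{\bb L}_P$ be its stabilisers in $\bb H$ and $\tilde{\bb H}$. Over $E$ they are Levi subgroups. The derived group of $\tilde{\bb L}_P$ is thus simply connected, and the $\lambda_\alpha$, for $\alpha\in\Sigma$, form a basis of the characters of $\tilde{\bb L}_P$. An element $\gamma\notin\Gamma_E$ sends $P$ to its opposite, whose fundamental weight of index $\beta$ is $-\lambda_{\iota\beta}$. So $\Gamma$ acts on this basis by \eqref{action}. In other words, the quotient of $\tilde{\bb L}_P$ by its derived group is $\bb D_\Sigma$.

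\begin{LM}\label{elliptic}
Every elliptic orbit is contained in $\Delta_E$.
\end{LM}
\begin{proof}
Take $P\in X_{\Delta_E}$ and put $\bb L=\bb L_P$. Realise $\Delta$ as a basis, adapted to $P$, of the roots of $\bb H$ with respect to a maximal $F$-torus of $\bb L$. Then $\gamma\circ\alpha=w(\eta(\gamma)\gamma(\alpha))$, where $w$ is the element of the Weyl group which sends $\eta(\gamma)\gamma(\Delta)$ to $\Delta$. As $\eta(\gamma)\gamma$ preserves the set of roots of $P$, the element $w$ is in the Weyl group of $\bb L$. Hence the twisted action on $\Delta-\Delta_E$ is the twisted action attached to the group $\bb L$.

Suppose that $\gamma\circ\alpha=\alpha$, with $\alpha\in\Delta-\Delta_E$ and $\gamma\notin\Gamma_E$. Let $K$ be the field of definition of the component of $\alpha$ in the diagram of $\bb L$, and $\Res_{K/F}\bb L'$ the corresponding factor of $\bb L_{ad}$. The element $\gamma$ fixes $K$, so $KE/K$ is quadratic. As $P$ is minimal, $\bb L'$ is anisotropic over $KE$. Thus $\bb L'=PGL(1,D)$, where $D$ is a central division $K$-algebra which remains a division algebra over $KE$. Its index $d$ must be odd. Since $\bb L'$ is an inner form, the twisted action of $\gamma$ on its diagram $A_{d-1}$ is the opposition involution. This has no fixed point for odd $d$, a contradiction.
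\end{proof}

\begin{prop}\label{orbits}
Let $\Omega'\subset\Omega$, and let $\Sigma$ be the union of the orbits in $\Omega'$. There is a bijection $\tilde H\backslash X_\Sigma\simeq\{\pm1\}^{\Omega'}$, under which $h\in H$ acts as multiplication by $(\epsilon_o(h))_{o\in\Omega'}$.
\end{prop}
\begin{proof}
By Lemma \ref{elliptic} we can fix $P\in X_\Sigma$. Put $\tilde{\bb L}=\tilde{\bb L}_P$. For $P'\in X_\Sigma$, the transporter $\mathcal T(P')$ from $P$ to $P'$ in $\tilde{\bb H}$ is an $\tilde{\bb L}$-torsor. Since $\rH^1(F,\tilde{\bb H})=1$, this identifies $\tilde H\backslash X_\Sigma$ with $\rH^1(F,\tilde{\bb L})$.

The map $\rH^1(F,\tilde{\bb L})\to\rH^1(F,\bb D_\Sigma)=\{\pm1\}^{\Omega'}$ is injective, because all twists of the derived group of $\tilde{\bb L}$ are simply connected. To see that it is onto, let $\bb T_1$ be an anisotropic maximal torus of this derived group, and $\bb T_2$ its centraliser in $\tilde{\bb L}$. Then $\bb T_2/\bb T_1=\bb D_\Sigma$, and $\rH^2(F,\bb T_1)=0$ by Tate--Nakayama duality. So $\rH^1(F,\bb T_2)$ already maps onto $\rH^1(F,\bb D_\Sigma)$.

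For $h\in H$, the fibre $\bb Z_h$ of $\tilde{\bb H}\to\bb H_{ad}$ above the image of $h$ is a $\bb Z$-torsor of class $\partial(h)$. The product map $\bb Z_h\times\mathcal T(P')\to\mathcal T(hP'h^{-1})$ is equivariant with respect to $\bb Z\times\tilde{\bb L}\to\tilde{\bb L}$. After pushing out to $\bb D_\Sigma$, this says that $h$ multiplies the class of $P'$ by the image of $\partial(h)$.
\end{proof}

\subsection{Distinction of the Steinberg representation}

\begin{proof}[Proof of Theorem C]
The group $\bb H$ contains no simple factor of $\bb G$, and $\bb A$ is its maximal central split torus. As $\omega_{H,E}$ is trivial on $A$, we may assume that $\chi$ is too. We apply Theorem A.

Let $P\in X_\Sigma$. The group $\bb L_P/\bb A$ is connected, and it has no non trivial rational character exactly when $\bb D_\Sigma$ is anisotropic. So the term of $P$ vanishes unless $\Sigma$ is the union of a set $\Omega'$ of elliptic orbits and $\chi$ is trivial on $L_P$. In that case it equals $(-1)^{r(P)}$. By Lemma \ref{elliptic}, and because a non elliptic orbit consists of two $\Gamma_E$-orbits, this sign is $(-1)^{|\Omega-\Omega'|}$.

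The stabiliser in $H$ of the class of $P$ in $\tilde H\backslash X_\Sigma$ is the product of $L_P$ and of the image of $\tilde H$, and $\chi$ is trivial on the latter. The number of $H$-orbits of $P\in X_\Sigma$ with $\chi_{|L_P}=\1$ is therefore the multiplicity of $\chi$ in the permutation representation on $\tilde H\backslash X_\Sigma$. By Proposition \ref{orbits}, this representation is $\bigotimes_{o\in\Omega'}(\1\oplus\epsilon_o)$. Hence $m(H,\chi)$ is the multiplicity of $\chi$ in the virtual representation
$$\sum_{\Omega'\subset\Omega}(-1)^{|\Omega-\Omega'|}\prod_{o\in\Omega'}(\1+\epsilon_o)=\prod_{o\in\Omega}\epsilon_o,$$
which is $\omega_{H,E}$ by Lemma \ref{product}.
\end{proof}

\begin{rem}
For $H=GL(m,D)$, with $D$ of index $d$, all characters factor through the reduced norm, and $\omega_{H,E}$ is its composite with $\eta^{md-1}$. We recover the main theorem of \cite{M}, now also in characteristic $2$.
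\end{rem}

\begin{rem}\label{two}
Let $H=SL(1,D)$, with $D$ the quaternion division algebra, so that $G=SL(2,E)$. Suppose that $E/F$ is ramified and that the residue field of $F$ has odd order $q$. Reduction maps $H$ onto the cyclic group of order $q+1$ in $\mathbb F_{q^2}^*$. Let $\chi$ be a non trivial character of this group with $\chi(-1)=1$. By Proposition \ref{orbits}, there are two orbits of $\theta$-split Borel subgroups. Their stabilisers are the norm one groups of copies of $E$ in $D$, and these reduce to $\{\pm1\}$. Theorem A gives $m(H,\chi)=2$. So the condition on $\chi$ in Theorem C is needed.
\end{rem}

\section{The case of orthogonal groups}\label{orth}

Suppose that $F$ has characteristic different from $2$. Let $V$ be a non degenerate quadratic space of dimension $n\geq1$, and put $G=GL(V)$ and $m(V)=m(O(V),\1)$. Let $N$ be the order of $F^*/F^{*2}$. It is $4$ in odd residual characteristic, and $2^{[F:\Q_2]+2}$ for a dyadic field. Define numbers $u_n$ by
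$$\sum_{n\geq0}u_nt^n=\frac1{1-\sqrt N\,t+t^2}.$$

\begin{thm}\label{orthogonal}
If $a$ is the dimension of the anisotropic kernel of $V$, then
$$2N\,m(V)=\begin{cases}
(u_n+1)(u_n+N-1)&\text{if }a=0,\\
u_n(u_n+\sqrt N)&\text{if }a=1,\\
u_n^2-1&\text{if }a=2,\\
u_n(u_n-\sqrt N)&\text{if }a=3,\\
(u_n-1)(u_n-N+1)&\text{if }a=4.
\end{cases}$$
The sum of the $m(V)$ over the isometry classes of dimension $n$ is $u_n^2$.
\end{thm}
\begin{proof}
The $\theta$-split parabolic subgroups correspond to the ordered orthogonal decompositions $V=V_1\perp\dots\perp V_k$ into nonzero subspaces. We have $r(P)=n-k$ and $P\cap O(V)=\prod O(V_i)$. The lattice $X_J$ of this group has one basis vector for each $V_i$ which is a hyperbolic plane, and the component group changes their signs independently. So $e(\prod O(V_i),\1)=1$ by \eqref{wedge}. By Theorem A and Witt's theorem, $m(V)$ is the sum of $(-1)^{n-k}$ over the sequences $(V_1,\dots,V_k)$ of nonzero isometry classes with sum $V$.

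Let $\mathcal G=F^*/F^{*2}\times\{\pm1\}$, with the commutative law $(d,s)(d',s')=(dd',ss'(d,d')_F)$, where $(\ ,\ )_F$ is the Hilbert symbol. The determinant and the Hasse invariant define a class $[V]\in\mathcal G$, which is multiplicative in orthogonal sums. Put $z=(1,-1)$, and let $h=(-1,1)$ be the class of the hyperbolic plane. A space is determined by its dimension and its class. The classes which occur are the $(d,1)$ in dimension $1$, all except $hz$ in dimension $2$, and all in higher dimensions (Section 63 of \cite{OM}).

For a character $\psi$ of $\mathcal G$, the expression found for $m(V)$ says that
$$M_\psi=\sum_Vm(V)\psi([V])t^{\dim V}\quad\text{is the inverse of}\quad A_\psi=\sum_V\psi([V])(-t)^{\dim V},$$
where we include the zero space, with $m(0)=1$. There are three cases.

If $\psi=\1$, then $A_\psi=1-Nt+(2N-1)t^2-2Nt^3/(1+t)$, and so
$$M_\psi=\frac{1+t}{(1-t)(1-(N-2)t+t^2)}=\sum_n u_n^2t^n.$$
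For the last equality, write $\sqrt N=x+x^{-1}$ and $u_n=x^n+x^{n-2}+\dots+x^{-n}$. This already proves the last assertion of the theorem.

If $\psi\neq\1$ and $\psi(z)=1$, then $A_\psi=1-\psi(h)t^2$, and $M_\psi=\sum_l\psi(h)^lt^{2l}$.

If $\psi(z)=-1$, then $A_\psi=1-g_\psi t+\psi(h)t^2$, where $g_\psi=\sum_d\psi(d,1)$. With $b$ and $d$ running over $F^*/F^{*2}$, we have
$$g_\psi^2=\sum_d\psi(d,1)\sum_b(b,-d)_F=N\psi(h),$$
whence $M_\psi=\sum_nu_n(g_\psi/\sqrt N)^nt^n$.

We now apply Fourier inversion on $\mathcal G$, which has order $2N$. The trivial character contributes $u_n^2$ to $2N\,m(V)$. Suppose that $n=2l$. The characters of the second kind contribute $N-1$ if $[V]\in\{h^l,h^lz\}$, and $-1$ otherwise. Those of the third kind contribute $Nu_n$ if $[V]=h^l$, $-Nu_n$ if $[V]=h^lz$, and $0$ otherwise. These three possibilities correspond to $a=0$, $4$ and $2$. Suppose that $n=2l+1$. The characters of the second kind do not contribute. Those of the third kind contribute $\sqrt Nu_n$ if $[V]$ is of the form $h^l(d,1)$, that is if $a=1$, and $-\sqrt Nu_n$ otherwise.
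\end{proof}

\begin{rem}
For $N=4$ we have $u_n=n+1$, and Theorem \ref{orthogonal} gives the five values and the total $(n+1)^2$ found in \cite{WZ} with the Bruhat--Tits building. For $F=\Q_2$, the totals for $n=1,2,3,4$ are $8$, $49$, $288$ and $1681$.
\end{rem}

\end{document}
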